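\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PU}{{\rm PU}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\HC}{\mathbb{H}_{\mathbb{C}}^{n}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}

\title{Algebraic fibrations and noncoherence of nonuniform complex hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every nonuniform arithmetic lattice in $\PU(n,1)$, $n\ge 2$, has a finite index subgroup which maps onto $\Z$ with a kernel of type $F_{n-1}$ but not of type $F_{n}$. We also prove that every nonuniform lattice in $\PU(2,1)$ with positive virtual first Betti number is noncoherent. In particular, no Picard modular group is coherent. The proofs use toroidal compactifications, as did P.~Py, who studied the groups obtained by filling the cusps of these lattices.
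\end{abstract}

\tableofcontents

\section{Introduction}

A group is {\it of type $F_{m}$} if it has a classifying space with finite $m$-skeleton. Types $F_{1}$ and $F_{2}$ amount to finite generation and finite presentability, so a group is {\it coherent} when all its subgroups of type $F_{1}$ are of type $F_{2}$. Type $F_{m}$ implies the homological condition $FP_{m}(\Q)$. Subgroups which have one of these properties but not the next are easy to find in products of free groups, and much harder to find in negative curvature. For hyperbolic groups their existence in every degree was a question of Brady~\cite{brady}. Llosa Isenrich and Py~\cite{lip} answered it with the following result:
\begin{center}
{\it A cocompact arithmetic lattice of the simplest type in $\PU(n,1)$ virtually maps onto $\Z$ with a kernel of type $F_{n-1}$ which is not of type $F_{n}$.}
\end{center}
Before that, Kapovich~\cite{kap13} had conjectured that lattices in semisimple Lie groups are noncoherent, apart from those in groups locally isomorphic to $\SL_{2}(\R)$ or $\SL_{2}(\C)$. He proved this for the cocompact lattices above, and for all cocompact lattices in $\PU(2,1)$ with positive virtual first Betti number. See also~\cite{fv} for compact aspherical K\"ahler surfaces. Stover~\cite{stover} gave an explicit lattice in $\PU(2,1)$ which maps onto $\Z$ with finitely generated kernel, and showed that cocompact lattices of the simplest type virtually do so.

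To our knowledge, the corresponding questions for nonuniform lattices have remained open beyond individual examples, even for the Picard modular groups $\PU(2,1,\OO_{K})$ of imaginary quadratic fields $K$. The cusps are responsible for this. They contain lattices of the Heisenberg group, so these groups are not virtually RFRS and the fibering theorems of Kielak and Fisher~\cite{kielak,fisher} do not apply. The quotient manifolds are not compact, so neither do Delzant's theorem~\cite{delzant} and the Morse theory of~\cite{lip}. Py~\cite{py} overcame the second difficulty by closing the cusps, and proved that the resulting {\it quotients} of deep enough lattices in $\PU(2,1)$ with $b_{1}>0$ are noncoherent. As he points out, this gives no information on the lattices themselves. We answer both questions for all nonuniform arithmetic lattices.

\begin{main}
Let $n\ge 2$ and let $\Gamma<\PU(n,1)$ be a nonuniform arithmetic lattice. There is a finite index subgroup $\Gamma_{0}<\Gamma$ with the following property. If $\Gamma_{1}<\Gamma_{0}$ has finite index, then $H^{1}(\Gamma_{1},\Q)\neq 0$, and every homomorphism $\phi:\Gamma_{1}\to\Z$ lying outside a certain finite union of proper subspaces of $H^{1}(\Gamma_{1},\Q)$ has a kernel of type $F_{n-1}$ which is not of type $FP_{n}(\Q)$.
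\end{main}

For surfaces, arithmeticity can be replaced by the hypothesis used by Kapovich and by Py.

\begin{theorem}\label{surfaces}
Let $\Gamma<\PU(2,1)$ be a nonuniform lattice with positive virtual first Betti number. Then some finite index subgroup of $\Gamma$ has a finitely generated normal subgroup which is not finitely presented.
\end{theorem}

These results give new cases of Kapovich's conjecture, also in higher rank.

\begin{cor}\label{consequences}
\begin{enumerate}
\item A nonuniform arithmetic lattice in $\PU(n,1)$ contains, for each $k$ with $2\le k\le n$, a subgroup of type $F_{k-1}$ and not of type $F_{k}$. In particular it is noncoherent if $n\ge 2$.
\item The group $\SL_{3}(\OO_{K})$ is noncoherent for every imaginary quadratic field $K$.
\item An arithmetic lattice of $\Q$-rank at least $2$ in a simple Lie group is noncoherent, unless it is commensurable with $\SL_{3}(\Z)$.
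\end{enumerate}
\end{cor}

The other rank one groups are treated in~\cite{kpv,kap13}, so the first item completes the proof of the conjecture for nonuniform arithmetic lattices of real rank one. The third item makes no claim about $\SL_{3}(\Z)$, whose coherence is a question of Serre~\cite{wall}.

Following~\cite{py}, we work with the Albanese map of the toroidal compactification, and in Section~\ref{albanese} we also examine what this map does to the boundary tori. The main ingredient is a way of removing these tori again. We perturb the real part of a holomorphic $1$-form by a function which tends to $+\infty$ along the boundary. Since the boundary has negative normal bundle, this function can be chosen plurisuperharmonic wherever critical points may appear. All the critical points then have index at least $n$, whether or not the homomorphism vanishes on the cusps.

Several other ingredients are borrowed. Holomorphic $1$-forms with finitely many zeros are the main tool of~\cite{lip}. The bound on the index by the Levi form goes back to Andreotti and Frankel~\cite{af}, and our use of it is in the spirit of the Lefschetz theorems for open varieties~\cite{gm}. The construction of enough $1$-forms is due to Eyssidieux~\cite{eyssidieux}, and the count of singular fibers in Section~\ref{albanese} follows Kapovich~\cite{kap98}. Real characters of quasi-projective groups have also been studied by Rogov~\cite{rogov} and Y.~Liu~\cite{liu}. The finite generation statement in Section~\ref{albanese} belongs to the same circle of ideas, but we do not use their results.

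Section~\ref{cusps} collects what we need about compactifications and $1$-forms. Section~\ref{morse} contains the Morse theoretic argument. The Main Theorem is proved in Section~\ref{arithmetic}, Theorem~\ref{surfaces} in Section~\ref{albanese} and Corollary~\ref{consequences} in Section~\ref{other}.

\section{Closed cusps and holomorphic $1$-forms}\label{cusps}

Throughout the text $n\ge 2$, and $e(\cdot)$ denotes the Euler characteristic. We keep the terminology of~\cite{py}.

\begin{defi}
A nonuniform lattice in $\PU(n,1)$ has {\it nice cusps} if all its parabolic elements are unipotent.
\end{defi}

Every nonuniform lattice has a torsion-free finite index subgroup with nice cusps~\cite{hummel}, and both properties pass to finite index subgroups. Let $\Gamma$ be such a lattice. We write $M_{\Gamma}=\HC/\Gamma$, we denote by $X_{\Gamma}$ the toroidal compactification of $M_{\Gamma}$, and we put $D=X_{\Gamma}-M_{\Gamma}$. We will use the following facts.

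\begin{enumerate}
\item The manifold $X_{\Gamma}$ is projective. The divisor $D$ is a disjoint union of Abelian varieties with negative normal bundles; in other words $\OO(-D)$ is ample on $D$. See~\cite{hs,mok} and~\cite[\S 2]{py}.
\item The compactification is canonical. If $\Gamma'$ is a lattice and $g\Gamma' g^{-1}\subset\Gamma$, the covering $M_{\Gamma'}\to M_{\Gamma}$ induced by $g$ extends to a morphism $X_{\Gamma'}\to X_{\Gamma}$.
\item The restriction $H^{1}(X_{\Gamma},\R)\to H^{1}(\Gamma,\R)$ is an isomorphism. Indeed, the kernel of the surjection $\Gamma\to\pi_{1}(X_{\Gamma})$ is normally generated by the centers of the cusp groups, and these centers have finite image in $H_{1}(\Gamma,\Z)$. Each class in $H^{1}(\Gamma,\R)$ is therefore represented by $\re\omega$ for a unique holomorphic $1$-form $\omega$ on $X_{\Gamma}$.
\item The $\ell^{2}$-Betti number $b_{i}^{(2)}(\Gamma)$ is nonzero exactly when $i=n$. This holds for cocompact lattices by~\cite{borel}, hence for all lattices by Gaboriau's proportionality theorem~\cite{gaboriau}. In particular $e(M_{\Gamma})>0$ when $n=2$.
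\end{enumerate}

The last fact gives the negative half of our statements, by a standard argument which is also used in~\cite{lmp}.

\begin{prop}\label{notfp}
The kernel of a nonzero homomorphism $\phi:\Gamma\to\Z$ is not of type $FP_{n}(\Q)$.
\end{prop}

\begin{proof}
A group of type $FP_{n}(\Q)$ has finite $\ell^{2}$-Betti numbers in degrees at most $n$. If a normal subgroup with infinite cyclic quotient has this property, the $\ell^{2}$-Betti numbers of the ambient group vanish in these degrees~\cite[Theorem 7.2]{luck}. But $b_{n}^{(2)}(\Gamma)\neq 0$.
\end{proof}

For a projective manifold $Y$, we identify $H^{0}(Y,\Omega^{1})$ with $H^{1}(Y,\R)$ by taking real parts. We call a subspace {\it rational} if it is spanned by rational classes.

\begin{prop}\label{generic}
Let $Y$ be a projective manifold with $b_{1}(Y)>0$ and let $U\subset Y$ be Zariski open. Assume that the Albanese map of $Y$ contracts no irreducible curve meeting $U$. Then the holomorphic $1$-forms having infinitely many zeros in $U$ lie in a finite union of proper rational subspaces.
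\end{prop}

\begin{proof}
Let $\mathcal{Z}$ be the set of these forms. It is constructible, by Chevalley's theorem applied to the projection of $\{(x,\omega)\in U\times H^{0}(Y,\Omega^{1}):\omega(x)=0\}$ to the second factor.

The zero set of a form $\omega\in\mathcal{Z}$ contains an irreducible projective curve meeting $U$. Let $B$ be its normalization. The forms whose pull-back to $B$ vanishes make up a complex subspace containing $\omega$. This subspace is rational, being the kernel of $H^{1}(Y,\R)\to H^{1}(B,\R)$, and it is proper by hypothesis.

There are only countably many rational subspaces. An irreducible complex variety which is covered by countably many closed subvarieties is equal to one of them. We conclude by writing $\mathcal{Z}$ as a finite union of irreducible locally closed sets.
\end{proof}

\section{Morse theory in the complement of a divisor}\label{morse}

We will use two results from the literature.

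\begin{enumerate}
\item The first concerns the invariants $\Sigma^{m}$ of Bieri, Neumann, Strebel and Renz~\cite{bns,br,renz}. Let $m\ge 1$, let $N$ be a compact connected manifold, possibly with boundary, whose universal cover $\widetilde{N}$ is $(m-1)$-connected, and let $\phi:\pi_{1}(N)\to\Z$ be nonzero. Suppose that a continuous function $f:\widetilde{N}\to\R$ with $f(\gamma x)=f(x)+\phi(\gamma)$ has an $(m-1)$-connected sublevel set. Then $-\phi$ belongs to $\Sigma^{m}(\pi_{1}(N))$, by the definition of this invariant. The theorem we need says that {\it if both $\phi$ and $-\phi$ belong to $\Sigma^{m}$, then the kernel of $\phi$ is of type $F_{m}$.}
\item If a line bundle on a projective manifold is ample on a closed algebraic subset, it has a Hermitian metric whose curvature is positive in a neighborhood of this subset~\cite[Proposition 3.3]{dp}.
\end{enumerate}

Let $Y$ be a projective manifold of dimension $n\ge 2$. Let $\Delta=\sum m_{j}\Delta_{j}$, with all $m_{j}>0$, be a divisor whose support has simple normal crossings, and let $U$ be the complement of this support. For $y\in Y$, let $T_{y}^{\Delta}\subset T_{y}Y$ be the intersection of the tangent spaces of the components $\Delta_{j}$ through $y$. Thus $T_{y}^{\Delta}=T_{y}Y$ if $y\in U$.

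\begin{defi}
The {\it critical set} $S(\omega)$ of a holomorphic $1$-form $\omega$ on $Y$ is the set of points $y\in Y$ such that $\omega$ vanishes on $T_{y}^{\Delta}$.
\end{defi}

\begin{prop}\label{key}
Let $\omega$ be a nonzero holomorphic $1$-form on $Y$ whose real part has integral periods, and let $\phi:\pi_{1}(U)\to\Z$ be the homomorphism that it defines. Assume that $\OO(-\Delta)$ is ample on a closed algebraic subset containing $S(\omega)$. Then the kernel of $\phi$ is finitely generated. If $U$ is aspherical, this kernel is of type $F_{n-1}$.
\end{prop}

\begin{proof}
The homomorphism $\phi$ is nonzero since $\pi_{1}(U)\to\pi_{1}(Y)$ is onto. Choose a Hermitian metric on $\OO(\Delta)$ whose curvature is negative on an open neighborhood $W$ of $S(\omega)$. Let $s$ be a section with divisor $\Delta$ and put
$$\rho=-\log\Vert s\Vert^{2}:U\to\R .$$
The function $\rho$ is proper and bounded below. On $U$ the form $i\partial\overline{\partial}\rho$ is the curvature form, so it is negative definite on $W\cap U$. Around any point $y\in Y$ there are coordinates $z_{1},\ldots,z_{n}$, centered at $y$, in which
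\begin{equation}\label{local}
\rho=-\sum_{j=1}^{k}m_{j}\log\vert z_{j}\vert^{2}+\psi ,
\end{equation}
with $\psi$ smooth on the whole chart. Here we have renumbered the components, and $k=0$ if $y\in U$. For $\varepsilon>0$ we consider the closed form
$$\theta=\re\omega+\varepsilon\,d\rho ,$$
which represents $\phi$ on $U$.

\medskip
{\it Step 1: for small $\varepsilon$, all the zeros of $\theta$ lie in $W$.} Let $y\in Y-W$. Since $y\notin S(\omega)$, there is a constant real vector field $v$ in the chart, involving only the coordinates $z_{k+1},\ldots,z_{n}$, such that $\re\omega(v)>0$ at $y$. By~\eqref{local} we have $d\rho(v)=d\psi(v)$. So on a small neighborhood of $y$ the function $\re\omega(v)$ is bounded below by a positive constant and $d\rho(v)$ is bounded. Hence $\theta(v)>0$ on the part of this neighborhood lying in $U$, for all small $\varepsilon$. Finitely many such neighborhoods cover the compact set $Y-W$. This proves the claim, and we now fix $\varepsilon$.

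\medskip
{\it Step 2: truncation.} Let $y\in Y-U$, and write $z_{j}=a_{j}+ib_{j}$ in the chart around $y$. The vector field
$$\nu_{y}=-\sum_{j=1}^{k}\Big(a_{j}\frac{\partial}{\partial a_{j}}+b_{j}\frac{\partial}{\partial b_{j}}\Big)$$
vanishes at $y$ and satisfies $d\rho(\nu_{y})=2\sum_{j\le k}m_{j}+d\psi(\nu_{y})$. Therefore $d\rho(\nu_{y})$ and $\theta(\nu_{y})$ are both positive at the points of $U$ close to $y$. A partition of unity gives a number $T$ and a vector field $\nu$, defined on a neighborhood of $\{\rho\ge T\}$ in $U$, with
$$d\rho(\nu)>0\quad{\rm and}\quad\theta(\nu)>0 .$$
It follows that $N=\{\rho\le T\}$ is a compact manifold with boundary and a deformation retract of $U$. Along $\partial N$, the field $\nu$ points outwards and $\theta(\nu)>0$.

\medskip
{\it Step 3: the indices.} The zeros of $\theta$ form a compact subset of the intersection of $W$ with the interior of $N$. We add to $\theta$ the differential of a $C^{2}$-small function, compactly supported in this open set, so that all the zeros become nondegenerate. They remain in $W$. Since $\re\omega$ is locally the differential of a pluriharmonic function, the local primitives of $\theta$ still have negative definite Levi form on $W\cap N$. The Hessian $H$ at a zero thus satisfies
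$$H(u,u)+H(iu,iu)<0$$
for every nonzero tangent vector $u$. If $H$ is positive definite on a real subspace $P$, then $P\cap iP=0$ and so $\dim_{\R}P\le n$. Every zero of $\theta$ therefore has index at least $n$.

\medskip
{\it Step 4: conclusion.} Let $\widehat{N}$ be the infinite cyclic cover of $N$ associated with $\phi$. A primitive $f$ of $\theta$ on $\widehat{N}$ is a proper Morse function. Choose on $N$ a gradient-like vector field for $\theta$ which coincides with $\nu$ near $\partial N$. Its negative points inwards along the boundary, so the descending flow is defined for all positive times. The usual deformation arguments then apply, with no contribution from the boundary. For regular values $a<b$, the set $\{f\le b\}$ is obtained from $\{f\le a\}$, up to homotopy, by attaching cells of dimension at least $n$. Letting $b$ tend to infinity, we see that the pair $(\widehat{N},\{f\le a\})$ is $(n-1)$-connected.

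The same holds for the pair formed by $\widetilde{N}$ and the preimage of $\{f\le a\}$. This preimage is thus connected, and it is $(n-2)$-connected if $U$ is aspherical. Hence $-\phi$ belongs to $\Sigma^{1}(\pi_{1}(U))$, and to $\Sigma^{n-1}(\pi_{1}(U))$ in the aspherical case. As $S(-\omega)=S(\omega)$, the same is true of $\phi$. The first result recalled above finishes the proof.
\end{proof}

\begin{rem}
The form $\omega$ is allowed to vanish identically on some components of $\Delta$. This is why we never need to know whether a cusp of an arithmetic lattice survives in the Albanese variety.
\end{rem}

\section{Arithmetic lattices and their commensurators}\label{arithmetic}

Let $\Gamma<\PU(n,1)$ be a nonuniform arithmetic lattice. Up to conjugacy, it is commensurable with the projective unitary group over $\OO_{K}$ of a Hermitian form $h$ of signature $(n,1)$, defined over an imaginary quadratic field $K$. Its commensurator is dense in $\PU(n,1)$. By a theorem of Shimura~\cite[\S 8]{shimura}, some finite index subgroup of $\Gamma$ has positive first Betti number; see also~\cite{eyssidieux}. We may therefore assume that $\Gamma$ is torsion-free, has nice cusps, and satisfies $b_{1}(\Gamma)>0$.

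The next statement is due to Eyssidieux~\cite{eyssidieux}. We include the short proof.

\begin{prop}\label{generate}
There is a finite index subgroup $\Gamma_{0}<\Gamma$ such that the holomorphic $1$-forms on $X_{\Gamma_{0}}$ span the cotangent space at every point of $M_{\Gamma_{0}}$.
\end{prop}

\begin{proof}
Let $\mathcal{V}$ be the space of $1$-forms on $\HC$ which come from a holomorphic form on $X_{\Gamma'}$, for some finite index subgroup $\Gamma'<\Gamma$. By facts 2 and 3 of Section~\ref{cusps}, it contains a nonzero form $\omega$ and is invariant under the commensurator of $\Gamma$.

Suppose that a nonzero tangent vector $v$ to $\HC$ is annihilated by all of $\mathcal{V}$. Then $(g^{\ast}\omega)(v)=0$ for all $g$ in the commensurator, hence for all $g\in\PU(n,1)$. This group is transitive on unit tangent vectors, so $\omega=0$, a contradiction. Thus $\mathcal{V}$ spans every cotangent space of $\HC$.

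For a normal subgroup $\Gamma'\triangleleft\Gamma$ of finite index, consider the points of $M_{\Gamma'}$ at which the holomorphic forms on $X_{\Gamma'}$ do not span the cotangent space. They form an algebraic set invariant under $\Gamma/\Gamma'$. Its image $Z(\Gamma')$ in $M_{\Gamma}$ is Zariski closed, and decreases when $\Gamma'$ does. By the previous paragraph, the intersection of all the sets $Z(\Gamma')$ is empty. Since $M_{\Gamma}$ is Noetherian, one of them is empty.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\Gamma_{0}$ be as above and let $\Gamma_{1}<\Gamma_{0}$ have finite index. Pulling back forms from $X_{\Gamma_{0}}$, we see that the holomorphic forms on $X_{\Gamma_{1}}$ span the cotangent spaces of $M_{\Gamma_{1}}$. In particular $b_{1}(\Gamma_{1})>0$, and the Albanese map of $X_{\Gamma_{1}}$ contracts no curve meeting $M_{\Gamma_{1}}$.

Proposition~\ref{generic} provides finitely many proper subspaces of $H^{1}(\Gamma_{1},\Q)$, among which we include the zero subspace. Let $\phi:\Gamma_{1}\to\Z$ lie outside them, and let $\omega$ be the corresponding holomorphic form on $X_{\Gamma_{1}}$. Its zero set $Z$ in $M_{\Gamma_{1}}$ is finite.

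We apply Proposition~\ref{key} with $Y=X_{\Gamma_{1}}$ and with $\Delta=D$ the boundary divisor. The critical set $S(\omega)$ is contained in the disjoint union of $D$ and $Z$, on which $\OO(-D)$ is ample. Since $U=M_{\Gamma_{1}}$ is aspherical, the kernel of $\phi$ is of type $F_{n-1}$. By Proposition~\ref{notfp}, it is not of type $FP_{n}(\Q)$.
\end{proof}

\section{Boundary curves and the Albanese map}\label{albanese}

We turn to Theorem~\ref{surfaces}. After passing to a finite index subgroup, the lattice $\Gamma<\PU(2,1)$ is torsion-free, has nice cusps and satisfies $b_{1}(\Gamma)>0$. Write $M=M_{\Gamma}$ and $X=X_{\Gamma}$. The components of $D$ are disjoint elliptic curves of negative self-intersection. The image of the Albanese map of $X$ is a surface or a curve, and the theorem follows from the two propositions below.

\begin{prop}\label{two}
If the Albanese image of $X$ is a surface, there is a nonzero homomorphism $\Gamma\to\Z$ whose kernel is finitely generated but not finitely presented.
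\end{prop}

\begin{proof}
The Albanese map contracts finitely many curves. Let $Z$ be their union, which may contain some components of $D$ and meet others. By blowing up points above $Z$, we obtain a surface $Y\to X$ in which the preimage of $D\cup Z$ has simple normal crossings. Write this preimage as $E\cup D'$, where $E=\bigcup E_{i}$ is the preimage of $Z$ and $D'$ is the strict transform of the union of the boundary curves which are not contracted. Its complement is $U=M-Z$.

The curves $E_{i}$ are contracted by a generically finite morphism, so their intersection matrix is negative definite~\cite{mumford}. We can thus find integers $r_{i}$ such that $(\sum r_{i}E_{i})\cdot E_{j}<0$ for all $j$, and the negativity of the matrix forces them to be positive. For $k$ large, the divisor
$$\Delta=D'+k\sum r_{i}E_{i}$$
satisfies $\Delta\cdot E_{j}<0$ for all $j$. Hence $\OO(-\Delta)$ is ample on $E$.

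By Proposition~\ref{generic}, a holomorphic $1$-form on $Y$ has finitely many zeros in $U$ if it avoids finitely many proper rational subspaces. For each component of $D'$, the forms which restrict to zero on it make up one more proper subspace, because this component is not contracted. Choose $\omega$ outside all these subspaces, such that $\re\omega$ has integral periods. Then $S(\omega)$ is contained in the union of $E$ and a finite set, and $\OO(-\Delta)$ is ample on this union.

By Proposition~\ref{key}, the homomorphism $\pi_{1}(U)\to\Z$ defined by $\re\omega$ has finitely generated kernel. It factors through the surjection $\pi_{1}(U)\to\pi_{1}(M)=\Gamma$. So the induced homomorphism $\Gamma\to\Z$ also has finitely generated kernel, and this kernel is not finitely presented by Proposition~\ref{notfp}.
\end{proof}

\begin{prop}\label{one}
If the Albanese image of $X$ is a curve, a finite index subgroup of $\Gamma$ has a finitely generated normal subgroup $\Lambda$ such that $H_{2}(\Lambda,\Q)$ is infinite dimensional. In particular, $\Lambda$ is not finitely presented.
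\end{prop}

\begin{proof}
Stein factorization gives a morphism $g:X\to C$ with connected fibers onto a smooth curve of positive genus. A fiber is connected and has self-intersection zero, so it is not contained in $D$. Thus $M\to C$ is onto. Let $F$ be its general fiber and let $\Lambda$ be the image of $\pi_{1}(F)$ in $\Gamma$. The group $\Lambda$ is finitely generated and normal, and $\Gamma/\Lambda$ is the orbifold fundamental group of $C$, for the orbifold structure given by the multiple fibers of $M\to C$; see~\cite{nori,cko}.

This orbifold is finitely covered by a closed Riemann surface of positive genus. We replace $C$ by this surface and $\Gamma$ by the corresponding finite index subgroup. The map from the new $M$ to the new $C$ extends to the new $X$, since $C$ has positive genus. We keep the same notation. We now have an exact sequence
$$1\to\Lambda\to\Gamma\to\pi_{1}(C)\to 1 .$$
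Let $B\subset C$ be a finite set outside which $M\to C$ is a locally trivial fibration. For $b\in B$ put $X_{b}=g^{-1}(b)$ and
$$\delta_{b}=e(X_{b}\cap M)-e(F).$$

\medskip
{\it Step 1: $\delta_{b}>0$ for some $b$.} If $C$ is an elliptic curve, then $\sum_{b}\delta_{b}=e(M)-e(C)e(F)=e(M)$, which is positive.

If $C$ has genus at least $2$, all the boundary curves are contained in fibers, since they are elliptic. The fiber $F$ is then compact. Let $X_{b}$ be a fiber containing a boundary curve. It is reducible, so $b\in B$ and $b_{2}(X_{b})\ge 2$. We also have $b_{1}(X_{b})\le b_{1}(F)$, because the specialization map $H_{1}(F,\Q)\to H_{1}(X_{b},\Q)$ is onto. The boundary curves are disjoint and have Euler characteristic zero, hence
$$e(X_{b}\cap M)=e(X_{b})\ge 3-b_{1}(F)>e(F).$$

\medskip
{\it Step 2: the local homology.} For $b\in B$ let $\overline{T}_{b}\subset X$ be the preimage of a small closed disc around $b$, and let $T_{b}=\overline{T}_{b}-D$. We view $F$ as a fiber over the boundary of the disc. The pair $(\overline{T}_{b},\overline{T}_{b}\cap D)$ has the homotopy type of $(X_{b},X_{b}\cap D)$. Removing a submanifold of real codimension $2$ subtracts its Euler characteristic, so $e(T_{b})=e(X_{b}\cap M)$. The pair $(T_{b},F)$ thus has Euler characteristic $\delta_{b}$. Its homology vanishes in degree $0$ and in degrees at least $4$. Therefore
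$$\dim H_{2}(T_{b},F;\Q)\ge\delta_{b}.$$

\medskip
{\it Step 3: the cover associated with $\Lambda$.} This cover is $M_{\Lambda}=M\times_{C}\widetilde{C}$, where the universal cover $\widetilde{C}$ is homeomorphic to a plane. Let $\widetilde{B}\subset\widetilde{C}$ be the preimage of $B$. Consider a closed disc $\Omega\subset\widetilde{C}$ whose boundary avoids $\widetilde{B}$. Join a base point of $\Omega$ to small discs around the points of $\Omega\cap\widetilde{B}$, by arcs which meet only at the base point. The preimage $M_{\Omega}$ of $\Omega$ is homotopy equivalent to the union of the corresponding copies of the spaces $T_{b}$, glued along $F$. By excision, $H_{2}(M_{\Omega},F;\Q)$ is the direct sum of the groups $H_{2}(T_{b},F;\Q)$, with one summand for each point of $\Omega\cap\widetilde{B}$.

When $\Omega$ is enlarged the system of arcs can be completed, so this group embeds as a direct summand of the next one. Each point of $B$ has infinitely many lifts. By Steps 1 and 2, the direct limit $H_{2}(M_{\Lambda},F;\Q)$ is infinite dimensional. Since $H_{1}(F,\Q)$ is finite dimensional, the exact sequence of the pair shows that $H_{2}(M_{\Lambda},\Q)$ is infinite dimensional as well. Finally $M_{\Lambda}$ is aspherical, so this group is $H_{2}(\Lambda,\Q)$.
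\end{proof}

\section{Other arithmetic groups}\label{other}

\begin{proof}[Proof of Corollary~\ref{consequences}]
For the first item, let $h$ and $K$ be as in Section~\ref{arithmetic}. Diagonalize $h$ and restrict it to a $K$-subspace of signature $(k,1)$. An indefinite Hermitian form of rank at least $3$ over $K$ is isotropic, by the Hasse--Minkowski theorem. So our lattice has a subgroup isomorphic to a nonuniform arithmetic lattice in $\PU(k,1)$, and we apply the Main Theorem to it. The second item follows, since $\SL_{3}(\OO_{K})$ contains ${\rm SU}(2,1,\OO_{K})$.

In the third item, the lattice $\Gamma$ is commensurable with the group of integral points of an absolutely almost simple group $\mathbf{G}$ over a number field $L$, of $L$-rank at least $2$. As $\mathbf{G}$ is isotropic and the Lie group is simple, $L$ has a single Archimedean place: it is $\Q$ or an imaginary quadratic field. By~\cite[Theorem 7.2]{bt}, $\mathbf{G}$ contains a split semisimple subgroup whose roots are the nonmultipliable relative roots of $\mathbf{G}$.

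If this root system is not $A_{2}$, the split subgroup contains two commuting subgroups of type $A_{1}$. Then $\Gamma$ contains the product of two non-Abelian free groups, which is noncoherent~\cite{grunewald}. If it is $A_{2}$ and $L\neq\Q$, the second item applies. If it is $A_{2}$ and $L=\Q$, the tables of Tits~\cite{tits} leave two possibilities.
\begin{enumerate}
\item The group $\mathbf{G}$ is isogenous to $\SL_{3}(A)$, for a central division algebra $A$ of degree $d$ over $\Q$. The case $d=1$ is the excluded one. If $d=2$, then $A$ contains an imaginary quadratic field and the second item applies. If $d\ge 3$, the units of norm one in an order of $A$ form a lattice in a noncompact simple Lie group, and so contain a non-Abelian free group. As scalar matrices they commute with $\SL_{3}(\Z)$, and we get a product of free groups again.
\item The group $\mathbf{G}$ is of type $E_{6}$, with anisotropic kernel of type $D_{4}$. It then contains, up to isogeny, the spin group of a rational quadratic form of dimension $10$ and Witt index $1$. The anisotropic part of this form is definite, by the Hasse--Minkowski theorem. So $\Gamma$ virtually contains a nonuniform arithmetic lattice of ${\rm SO}(9,1)$, which is noncoherent~\cite{kpv}.\qedhere
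\end{enumerate}
\end{proof}

We end with a remark on the scope of the method. Every argument in Sections~\ref{arithmetic} and~\ref{albanese} starts from a nonzero holomorphic $1$-form. Together with the cocompact case~\cite{kap13}, Theorem~\ref{surfaces} shows that a coherent lattice in $\PU(2,1)$ would have no finite index subgroup with infinite Abelianization. We do not know how to treat such lattices, if they exist, and Kapovich's conjecture remains open for them.

\end{document}
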